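\documentclass[leqno,12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\newtheorem{ques}[defn]{Question}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Example B}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{The optimal Noether inequality in canonical dimension $n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge3$, we find the optimal Noether inequality for varieties of general type whose canonical image has dimension at least $n-1$, and we construct varieties attaining it.
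\end{abstract}
\maketitle

\section{Introduction}

A basic problem in the geography of varieties of general type is to bound the canonical volume from below by the geometric genus. For minimal surfaces the answer is Noether's inequality $K^2\ge 2p_g-4$. For a complex $n$-fold $X$ the answer depends on the dimension $d_1$ of the canonical image. If $d_1=n$, Kobayashi \cite{K} proved the optimal bound $\vol(X)\ge 2(p_g(X)-n)$. With no condition on $d_1$, the slope can be doubly exponentially small in $n$ \cite{ETW}. We study the first intermediate case.

\begin{ques}\label{q}
What is the optimal inequality $\vol(X)\ge a\,p_g(X)-a'$ for $n$-folds of general type with $d_1=n-1$?
\end{ques}

For $n=3$ it is $\vol(X)\ge\frac43p_g(X)-\frac{10}3$, by \cite{K} and \cite{CCJ}. Chen and Lai \cite{CL} extended Kobayashi's examples to all dimensions, with $\vol(X)=\frac{n+1}np_g(X)-\frac{n^2+1}n$. Chen, Jiang and Li \cite[Theorem 5.1]{CJL} proved a lower bound of slope $\frac8{3(n-1)}$. Chen, Esser and Wang \cite{CEW} showed that the least volume is $6/(2n+(n\bmod 3))$, and their proof gives a lower bound with this slope.

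The answer involves a recursion. Throughout the paper we write
$$d=n-1,\qquad 2n=3b+\alpha\quad\text{with }b\in\mathbb Z,\ \alpha\in\{0,1,2\},$$
$$\theta_1=1,\qquad \theta_r=1-\frac1{(2r+1)\theta_{r-1}-1}\quad(r\ge2).$$
The sequence begins $1,\frac34,\frac{13}{17},\frac{83}{100}$. Put $\lambda_n=\frac2b+\frac{2\gamma}{b^2}$, where
$$\gamma=\begin{cases}
\frac23&\text{if }\alpha=0,\\[3pt]
\frac{\Theta}{3\Theta-1},\quad \Theta=(4b-1)\theta_{d-1}-2,&\text{if }\alpha=1,\\[3pt]
\frac{2(\Theta+1)}{(15b-4)\Theta-7},\quad\Theta=3(5b-3)\theta_{d-2}-10,&\text{if }\alpha=2.
\end{cases}$$
For $n=3,\dots,7$ this gives $\lambda_n=\frac43,\ \frac{97}{93},\ \frac{1039}{1395},\ \frac7{12},\ \frac{121343}{240464}$.

\begin{mainA}
Let $X$ be a smooth projective variety of general type of dimension $n\ge3$ with $d_1\ge n-1$. Then
$$\vol(X)\ \ge\ \lambda_n\,\bigl(p_g(X)+n-1\bigr)-\frac{4n}b .$$
\end{mainA}

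\begin{mainB}
For each $n\ge3$, equality holds in Theorem A for varieties with $d_1=n-1$ and arbitrarily large $p_g$.
\end{mainB}

\begin{cor}
Theorem A answers Question \ref{q}. The optimal slope is $\lambda_n$, and $n\lambda_n\to3$ as $n\to\infty$.
\end{cor}

Theorem A makes no assumption on $p_g$ or on the singularities of the minimal model. For $n\ge4$, Example B has smaller slope than the examples of \cite{CL} with $d_1=n-1$. We do not claim that it has a Gorenstein minimal model.

Both the proof and the construction follow the diagram
$$\begin{array}{ccccc}
F&\longrightarrow&\bP^{d-1}&\longrightarrow&\text{point}\\
\cap&&\cap&&\cap\\
X&\longrightarrow&\bP(\cV)&\longrightarrow&B
\end{array}$$
where $B$ is a curve and $X\to\bP(\cV)$ has fibres of genus two. In the extremal case $F$ is birational to a weighted hypersurface with the least volume allowed by \cite{CEW}. The recursion measures how unbalanced $\cV$ can be if this hypersurface is to have canonical singularities.

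Section 2 estimates the volume on a surface section, which suffices when $3\mid n$. Section 3 determines the fibre $F$. Section 4 proves an inequality for valuations, and Section 5 turns it into a volume bound. Theorem A is proved in Section 6, and Example B is constructed in Section 7. Section 8 lists some open questions.

\section{Surface sections}

Let $V$ be a smooth projective variety of general type of dimension $k+1\ge3$. Let $\pi\colon V\to T$ be a fibration whose general fibre is a curve $C$. Let $H$ be the pull-back of a free and big divisor of degree $\delta$ on $T$, and suppose that $K_V\sim H+Z$ with $Z\ge0$.

After blowing up, $Z$ has simple normal crossing support and $V$ maps to its canonical model $V_0$. Let $L$ be the pull-back of $K_{V_0}$. Then
$$L\sim_\bQ H+N,\qquad N:=Z-K_{V/V_0}\ge0 .$$
Put $\xi=L\cdot C$. Let $S$ be the intersection of $k-1$ general members of $|H|$. We keep the same letters for restrictions to $S$, so that $H\equiv\delta C$ and $K_S\sim kH+Z$. We write $D_W$ for the coefficient of $W$ in $D$.

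Part $(a)$ below is a variant of the vanishing argument of \cite[Theorem 2.1]{CEW}.

\begin{lem}\label{key}
\begin{enumerate}[$(a)$]
\item Let $W\subset S$ be an irreducible curve with $L\cdot W>0$, and let $q$ be the denominator of $N_W$. Then $kN_W\ge Z_W+1-\frac1q$. In particular, $(k+1)N_W\ge Z_W+1$ if $Z_W>0$.
\item Let $D$ be a vertical $\bQ$-divisor on $S$. Suppose that every vertical curve $W$ has $D_W\ge0$ if $L\cdot W>0$, and $D\cdot W\le0$ if $L\cdot W=0$. Then $D\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $m\ge1$. By Kawamata--Viehweg vanishing, $|(m+k)H+Z+\lceil mN\rceil|$ restricts onto $|K_S+mH+\lceil mN\rceil|$. Adding the effective divisor $(m+k-1)Z-\lceil mN\rceil$ to a member of the first system gives a member of $|(m+k)K_V|$, which contains $(m+k)(Z-N)$. So every member of either system is at least $Z+\lceil mN\rceil-(m+k)N$.

On $S$, the class $L$ is the sum of an ample class and an effective divisor supported on $L$-trivial curves. Hence $W$ is not a fixed component for $m\gg0$, and $kN_W\ge Z_W+\lceil mN_W\rceil-mN_W$. A suitable residue of $m$ modulo $q$ gives the first assertion. If $Z_W>0$, then $N_W\ge\frac1q$, which gives the second.

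For $(b)$, write $D=D^+-D^-$ without common components. Then $L\cdot D^-=0$ and $(D^-)^2\ge D^+\cdot D^-\ge0$. So $D^-=0$ by the Hodge index theorem.
\end{proof}

The adjunction in the next proof is modelled on \cite[Proposition 2.9]{CCJ}. Put
$$P_\kappa(t)=t\Bigl(2\delta-\frac{(d\delta+2)t}\kappa\Bigr),\qquad \xi_\kappa=\frac{\kappa\delta}{d\delta+2}.$$
The function $P_\kappa$ increases up to $t=\xi_\kappa$, where it takes its maximum $\delta\xi_\kappa$.

\begin{prop}\label{base}
Suppose that $\dim V=n$, so that $k=d$.
\begin{enumerate}[$(a)$]
\item Suppose that $g(C)=2$ and $Z|_C$ is twice a point. Then $\xi\ge\min(\xi_3,\frac2b)$, and $\vol(V)\ge P_3(t)$ for $t=\frac2b$ and for all $t\le\xi$.
\item In all other cases, $\vol(V)\ge P_4(\frac4n)=\frac4{n^2}\bigl((n+1)\delta-2\bigr)$.
\end{enumerate}
\end{prop}
\begin{proof}
We compute on $S$. Since $L$ and $H$ are nef and $N\ge0$, we have $\vol(V)\ge L^2=\delta\xi+L\cdot N$.

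Suppose $g(C)\ge3$. Let $Q$ be the pull-back of the relative canonical divisor of the relatively minimal model of $S\to\pi(S)$. It is nef by Arakelov's theorem. Lemma \ref{key}$(a)$ gives
$$dL^2\ge L\cdot K_S\ge L\cdot Q-2\xi\ge4\delta-2L^2/\delta .$$
So $L^2\ge\delta\xi_4\ge P_4(\frac4n)$.

Suppose $g(C)=2$. Let $E$ be the reduced horizontal part of $Z$, and put $r=E\cdot C$ and $\kappa=r+2$. The horizontal part of $Z+E$ is $\frac\kappa rE$. That of $N$ is $\frac\xi rE$, since the hyperelliptic involution acts on the canonical model. If $\xi\ge\xi_\kappa$, then $L^2\ge\max P_\kappa$ and we are done. So let $\xi<\xi_\kappa<\kappa/d$.

Contract successively the vertical $(-1)$-curves disjoint from $E$, and let $Q=K_S+E-R$ be the pull-back of the resulting divisor $K+E$. Then $R\ge0$ is vertical, $Q$ is nef on fibres, and $Q\cdot E=2p_a(E)-2\ge-2r$. By both parts of Lemma \ref{key}, the vertical divisor
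$$N-\tfrac\xi\kappa(Z+E-R)\equiv L-\tfrac\xi\kappa Q-\bigl(1-\tfrac{d\xi}\kappa\bigr)H$$
is effective. Intersecting with $E$ gives $L\cdot E\ge r\bigl(\delta-\xi(d\delta+2)/\kappa\bigr)>0$. Hence $L^2\ge P_\kappa(\xi)$, and Lemma \ref{key}$(a)$ applies to a component of $E$.

If $r=2$, it gives $\xi\ge\frac4n$. If $r=1$ and $\xi=p/q$ in lowest terms, it gives $3q\le dp+1$. Since $2d\le3b$, we get $2q\le bp+\frac23$, and so $\xi\ge\frac2b$.
\end{proof}

\section{Genus two fibrations over projective space}

In Sections 3--5 we assume $\alpha\neq0$. Thus $b\ge3$ is odd if $\alpha=1$, and $b\ge2$ is even if $\alpha=2$.

\begin{defn}
A \emph{standard hypersurface} is a hypersurface
$$Y=\{z^2=f(x_1,\dots,x_d,y)\}\subset\bP(1^d,b,n+b),\qquad f=\sum_{j=0}^5a_j(x)y^j,$$
with canonical singularities and $a_5\ne0$. Here $\deg f=5b+\alpha$, $\deg a_5=\alpha$, $K_Y=\cO(1)$ and $K_Y^d=\frac2b$.
\end{defn}

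By a \emph{valuation} we mean $v=c\ord_G$, where $G$ is a prime divisor on some smooth model and $c\in\bQ_{\ge0}$. The \emph{log order} of a rational top form $\Omega$ is $A_v(\Omega)=c(\ord_G\Omega+1)$. It is unchanged under finite extensions. We recall the description of such valuations by discs (cf.\ \cite[1.4.4]{B}).

\begin{lem}\label{disc}
Let $K$ be a function field and $v$ a valuation of $K(y)$, extended to $\overline K(y)$. There are $r\in\overline K$ and $\rho\in\bQ$ such that $v(\sum c_j(y-r)^j)=\min(v(c_j)+j\rho)$. Moreover, $v(y-r')\le\rho$ for all $r'\in\overline K$, and $A_v(\Omega\wedge dy)=A_v(\Omega)+\rho$ for a top form $\Omega$ of $K$.
\end{lem}
\begin{proof}
Either $v$ is trivial on $K$, or its residue field is transcendental over that of $v|_K$. In both cases it has the stated form. Over $K(r)$, the form $\Omega\wedge d\log(y-r)$ has the same log order as $\Omega$.
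\end{proof}

\begin{prop}\label{fibre}
In the setting of Section 2, let $V=F$ have dimension $d$, let $T=\bP^{d-1}$, and let $H$ be the hyperplane class. Suppose that $g(C)=2$ and $Z|_C$ is twice a point. If the canonical model of $F$ is not a standard hypersurface, then
\begin{enumerate}[$(a)$]
\item $\xi\ge\frac3d$;
\item $L^2\cdot H^{d-2}\ge\frac2b\bigl(1+\frac3{5b}\bigr)$ when $\alpha=2$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E$ be the horizontal component of $Z$. Write the generic fibre as $z^2=f(y)=\sum_{j\le5}a_jy^j$, with $E$ at infinity. We take $y,z,a_j$ homogeneous in $x$, and normalize $z$ so that the forms corresponding to $|H|+Z$ are spanned by the $x_i\omega$, where
$$\omega=\Omega\wedge dy/z,\qquad\Omega=\textstyle\sum\pm x_i\,dx_1\wedge\cdots\widehat{dx_i}\cdots\wedge dx_d .$$
Then $\deg z=n+\deg y$. The change $y\mapsto\lambda y+r$ multiplies $z$ by $\lambda$ and $a_5$ by $\lambda^{-3}$.

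\step{Step 1.} \emph{Local coordinates.}
Let $\Delta\subset T$ be a prime divisor, with valuation $v$ extended to the algebraic closure. Two discs containing at least three roots of $f$ must meet, so there is a smallest such disc. It contains the average of the roots lying in it, which belongs to the henselization. So it contains a rational point, and we translate $y$ to make this point $0$. Put
$$\psi(\tau)=\min_j\bigl(v(a_j)+(j-2)\tau\bigr).$$
This function is concave, has slopes in $[-2,3]$, and takes integer values at integers. Rescaling $y$ translates $\tau$ by an integer.

Call $\Delta$ \emph{good} if $\psi\ge0$ at some integer. In that case we rescale so that $\psi(0)\ge0>\psi(-1)$. Otherwise call $\Delta$ \emph{bad}, and rescale so that $v(a_5)\ge2$. Denote the resulting coordinate by $y_\Delta$, and put $\alpha_\Delta=v(a_5)\ge0$. One coordinate serves for almost all $\Delta$, and
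\begin{equation}\label{cong}
\textstyle\sum\alpha_\Delta\deg\Delta\equiv2n\equiv\alpha\pmod 3 .
\end{equation}

Let $W\subset F$ be a prime divisor over $\Delta$, of multiplicity $m_W$ in $\pi^*\Delta$. Put $v=\ord_W/m_W$, $\tau_W=v(y_\Delta)$ and $w=(Z_W+1)/m_W$. Lemma \ref{disc} gives $w=1+\rho-\frac12v(f)$. By the choice of origin, at most two roots $r$ have $v(y_\Delta-r)>\tau_W$. The others have $v(y_\Delta-r)=\min(\tau_W,v(r))$. Hence
\begin{equation}\label{w}
w\ \ge\ 1-\tfrac12\psi(\tau_W)\ \ge\ 1-\tfrac12(\alpha_\Delta+3\tau_W).
\end{equation}
We draw two consequences.
\begin{enumerate}[(i)]
\item If $\Delta$ is bad, then $\psi\le\frac15$, so $w\ge\frac9{10}$. Also $Z_W>0$: otherwise $m_W=1$, so $\tau_W$ is an integer and $w\ge\frac32$, a contradiction.
\item Let $\Delta$ be good and $\tau_W=-u<0$. Then $w\ge\frac32u$ for $u\le1$, and $w\ge1+\frac u2$ for $u\ge1$. Since $m_Wu$ is an integer, $Z_W>0$. We always have $w\ge\frac u2$. If $\alpha_\Delta\le5$, then $w\ge\frac9{10}u$; for $u\ge1$, average $1+\frac u2$ and $\frac32(u-1)$ with weights $\frac35$ and $\frac25$.
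\end{enumerate}

\step{Step 2.} \emph{A comparison divisor.}
Given integers $0\le\beta_\Delta\le\alpha_\Delta$, put
$$\Pi=\sum_Wm_W\max\Bigl(0,\frac{\beta_\Delta-\alpha_\Delta}3-\tau_W\Bigr)W,\qquad 3b'=2n-\sum\beta_\Delta\deg\Delta .$$
Let $t$ be a local equation of $\Delta$. Near a fibre of $S$ over $\Delta$, the divisor $6E+3\Pi$ is the polar divisor of $a_5y_\Delta^3/t^{\beta_\Delta}$. We may blow up so that these functions are morphisms. So $2E+\Pi$ is nef on fibres. The leading term of $a_5y^3$ along $E$ is independent of the coordinate and has degree $2n$. Divided by the equation of $\sum\beta_\Delta\Delta$, it trivializes $\cO_S(3b'H+6E+3\Pi)|_E$. Therefore $(2E+\Pi)\cdot E=-b'$ on $S$.

\step{Step 3.} \emph{We have $\xi\ge\frac2b$. If $\xi<\frac3d$, then}
\begin{equation}\label{star}
\text{all $\Delta$ are good and }\textstyle\sum\alpha_\Delta\deg\Delta=\alpha .
\end{equation}
Since $\frac3d\ge\frac2b$, we may assume $\xi<\frac3d$. Lemma \ref{key}$(a)$ with $k=d-1$ then forces $L\cdot E=0$. Take $\beta_\Delta=\min(\alpha_\Delta,2)$. If $\Pi_W>0$, then $Z_W>0$ by (i) and (ii), and $Z_W+1\ge\frac32\Pi_W$ by \eqref{w}. So $N-\frac\xi2(2E+\Pi)$ is effective by Lemma \ref{key}. Intersecting with $E$ gives $\xi b'\ge2$. Hence $3b'>2d$, that is, $\sum\beta_\Delta\deg\Delta<2$. With \eqref{cong} this gives \eqref{star} and $b'=b$.

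\step{Step 4.} \emph{Condition \eqref{star} implies that the canonical model is standard.}
By \eqref{star} there is a coordinate $y$ of degree $b$ such that each $y_\Delta$ is a unit times $y+r_\Delta$. Let $\cE$ be the sheaf of expressions $\lambda y+r$ of degree $b$ with $\lambda$ and $r-\lambda r_\Delta$ regular along each $\Delta$. It is reflexive, and there is an exact sequence
$$0\to\cO(b)\to\cE\xrightarrow{\ \lambda\ }I\to0,$$
where the ideal $I$ is trivial in codimension one.

At a point of codimension two, $\cE$ is free. Since all $\Delta$ are good, $\sum a_jy^j1^{5-j}$ is a local section of $\operatorname{Sym}^5\cE$ there. Hence $a_5\in I^5$. But $a_5$ is a nonzero form of degree $\alpha\le2$, so $I$ is trivial in codimension two. Removing a set of codimension at least three does not change $H^1(\cO(b))=0$. So $1$ lifts to a global section of $\cE$. Taking this section as $y$, all $a_j$ become polynomials.

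Thus $F$ is birational to $Y=\{z^2=f\}\subset\bP(1^d,b,n+b)$. Away from the point $o=\{x=0\}$, the dualizing sheaf of $Y$ is generated by the forms $x_i\omega$, which are regular on $F$. So $Y$ is canonical there. In particular $f$ is square-free and $Y$ is normal.

On $C$, the functions $y$ and $z$ have poles of order $2$ and $5$. Since $\alpha>0$, the only monomial of degree $m$ with a pole of order at least $2m/b$ is $y^{m/b}$. For divisible $m$, the moving part of $|mK_F|$ has degree $m\xi\ge2m/b$ on $C$. So some $m$-canonical form of $F$ involves $y^{m/b}$, and it generates $\cO_Y(mK_Y)$ at $o$. Hence $Y$ is canonical. Together with Step 3, this proves $(a)$.

\step{Step 5.} \emph{Proof of $(b)$.}
Now $2d=3b$, so $\frac9{10d}=\frac3{5b}$. On $S$ we have $L^2=\xi+L\cdot N$. If some $\Delta$ is bad, then (i) and Lemma \ref{key}$(a)$ give $L\cdot N\ge\frac9{10d}\xi$, as required.

Otherwise $\sum\alpha_\Delta\deg\Delta=2+3j$ with $j\ge1$. Take $\beta_\Delta=\alpha_\Delta$, so that $b'=b-j$. Put $(i,\kappa)=(1,\frac{10}9)$ if $j=1$, and $(i,\kappa)=(2,2)$ if $j\ge2$. The effective divisor $M=(b-i)H+2E+\Pi$ is nef on $S$ by Step 2. By (ii), Lemma \ref{key}$(a)$ and $d\xi\ge3$, we have $L\cdot(2E+\Pi)\le\kappa d\,L\cdot N$. Therefore
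\begin{align*}
2=M\cdot H\le M\cdot L&\le(b-i)\xi+\kappa d(L^2-\xi)\\
&\le(b-i)\tfrac2b+\kappa d\bigl(L^2-\tfrac2b\bigr).
\end{align*}
Since $i/\kappa\ge\frac9{10}$, this proves $(b)$.
\end{proof}

\section{Valuations on a standard hypersurface}

We first record some bounds. By induction, $\frac34\le\theta_r\le1$. If $\alpha=1$, then
\begin{equation}\label{num1}
\Theta\ge3b-\tfrac{11}4,\qquad 3\gamma-1=\tfrac1{3\Theta-1}\le\tfrac3{17b}.
\end{equation}
If $\alpha=2$, put $\phi=\frac{3\Theta}{5(\Theta+1)}$. Then $\Theta=11$ for $b=2$, and in general
\begin{equation}\label{num2}
\Theta\ge\max(11,6b-4),\quad\phi\ge\tfrac{11}{20},\quad\gamma=\tfrac2{5(5b+1)\phi-7}\le\tfrac9{50b}.
\end{equation}

In this section, valuations are nonnegative on the polynomial ring under consideration. We write $A(v)$ for the log discrepancy on affine space. Lemma \ref{disc} gives the following.

\begin{lem}\label{rad}
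Let $v$ be a valuation on a polynomial ring $P[t]$, let $u=v|_P$, and put $\rho=A(v)-A(u)$. Let $p=\sum_{j\le m}p_jt^j$.
\begin{enumerate}[$(a)$]
\item $v(t)\le\rho$, \ $v(\partial_tp)\ge v(p)-\rho$, \ and \ $v(p)\le u(p_m)+m\rho$.
\item If $v(p)\ge2A(v)$ and $v(t)\ge2A(u)$, then $u(p_j)\ge(2-j)v(t)+2A(u)$ for $j=0,1,2$.
\end{enumerate}
\end{lem}
\begin{proof}
Part $(a)$ is immediate. In $(b)$, it shows that $p$, $t\partial_tp$ and $t^2\partial_t^2p$ have value at least $2v(t)+2A(u)$. So do all multiples of $t^3$. Now solve for $p_2t^2$, $p_1t$ and $p_0$.
\end{proof}

\begin{lem}\label{fac}
Let $u$ be a valuation on $\bC[x_1,\dots,x_r]$, or on $\bC[x_1,\dots,x_r,y]$ with $\deg y=b$. Let $p\neq0$ be homogeneous of degree $m$.
\begin{enumerate}[$(a)$]
\item $u(p)\le mA(u)$.
\item Suppose $u(p)>\theta mA(u)$ with $\theta\ge\frac12$. Then there is a linear form $x$ with $u(x)>\theta A(u)$, and $x^k\mid p$ for an integer $k>\theta m$.
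\end{enumerate}
\end{lem}
\begin{proof}
The multiplicity of $p$ is at most $m$, so its log canonical threshold is at least $\frac1m$. This is $(a)$.

An irreducible $p$ of degree $m\ge2$ has threshold at least $\frac2m$. This is clear for $p=y$. Otherwise substitute $y=t^b$, which keeps $p$ reduced, and restrict to a general plane through the origin. This gives $m$ distinct lines, and neither operation increases the threshold.

So in $(b)$ some linear factor $x$ has $\chi:=u(x)/A(u)\in(\theta,1]$. Write $p=x^kp'$ with $x\nmid p'$. Inversion of adjunction along $x=0$ gives $u(p')\le(m-k)(A(u)-u(x))$. Hence $\theta m<k\chi+(m-k)(1-\chi)\le\max(k,\frac m2)$.
\end{proof}

The next lemma is the source of the recursion.

\begin{lem}\label{tail}
Let $g\in\bC[x_1,\dots,x_r]$ be a form of degree $2r+2$, possibly zero. Suppose that $u(g)\ge2A(u)$ and $u(x_1)>\theta_rA(u)$. Then $r\ge2$. Moreover, after a linear change of $x_2,\dots,x_r$, there is a monomial valuation $\nu$ with
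$$A(\nu)=1,\qquad\nu(x_1)\ge\tfrac23,\qquad\nu(x_r)=0,\qquad\nu(g)\ge2 .$$
\end{lem}
\begin{proof}
We use induction on $r$. Since $u(x_1)\le A(u)$, we have $r\ge2$. Write $g=\sum g_jx_1^j$, and let $A'$ be the log discrepancy of $u$ on $\bC[x_2,\dots,x_r]$. From $u(x_1)>\theta_r(u(x_1)+A')$ we get
$$u(x_1)>\bigl((2r+1)\theta_{r-1}-2\bigr)A'\ge3A'.$$
Lemma \ref{rad}$(b)$ now gives
$$u(g_0)>(2r+2)A',\qquad u(g_1)>(2r+1)\theta_{r-1}A',\qquad u(g_2)\ge2A'.$$
So $g_0=0$. If $g_1=0$, take $\nu=\ord_{x_1}$. Otherwise Lemma \ref{fac} gives $x_2$ with $u(x_2)>\theta_{r-1}A'$. This forces $r\ge3$, and then $x_2^6\mid g_1$. Take the valuation given by induction for $g_2$, give $x_1$ weight $2$, and divide by $3$.
\end{proof}

\begin{prop}\label{val}
Let $z^2=f$ be a standard hypersurface. Let $\partial$ be a constant vector field in the variables $x$ with $\partial^\alpha a_5\neq0$, and put $s=\partial^\alpha f$. If a valuation $v$ on $\bC[x,y]$ has $v(f)\ge2A(v)$, then
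$$v(s)+A(v)-\tfrac12v(f)\ \ge\ 5\gamma\sum_{i=1}^dv(x_i).$$
\end{prop}
\begin{proof}
The hypersurface is canonical, so the pair defined by $\frac12\operatorname{div}f$ is klt on each chart $x_j=1$. Thus, in any homogeneous coordinates, every nontrivial monomial valuation $\nu$ satisfies
\begin{equation}\label{klt}
\nu(f)<2A(\nu)\qquad\text{if $\nu(x_j)=0$ for some $j$.}
\end{equation}

Choose new coordinates with $\partial=\partial/\partial x_1$, such that $e_1=v(x_1)$ is maximal among linear forms not killed by $\partial$. Let $u$ be the restriction of $v$ to $\bC[x_2,\dots,x_d,y]$. Put $A=A(u)$ and $\rho_1=A(v)-A\ge e_1$. Let $A'$ be the log discrepancy of $v$ on $\bC[x_2,\dots,x_d]$, and put $\rho=A-A'$.

By Gaussian elimination, the sum of the values of any basis of linear forms is at most $e_1+A'$. By Lemma \ref{rad}$(a)$, the left side of the proposition is at least $2A(v)-\alpha\rho_1$. So it suffices to derive a contradiction from
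\begin{equation}\label{con}
(2-\alpha)\rho_1+2A<5\gamma(e_1+A').
\end{equation}
Write $f=\sum f_jx_1^j$. After scaling $f$ and translating $y$ by a form in $x_2,\dots,x_d$, the polynomial $f_\alpha$ is a monic quintic in $y$ with no $y^4$ term.

\step{Case $\alpha=1$.}
Apply Lemma \ref{rad}$(a)$ to $y$ over $\bC[x]$. Since $v(a_5)\le e_1$, it gives $2A(v)\le e_1+5(A(v)-e_1-A')$. So $A(v)\ge\frac53(e_1+A')-\frac13e_1$. Subtracting this from \eqref{con} and using \eqref{num1}, we get $A<\frac13e_1+\frac5{51}(e_1+A)$. Hence $e_1>2A$, and Lemma \ref{rad}$(b)$ gives
\begin{equation}\label{fj}
u(f_j)\ge(2-j)e_1+2A\qquad(j=0,1,2).
\end{equation}
From $u(f_1)\le5\rho$ we get $e_1+2A\ge\frac53(e_1+2A')$. So \eqref{con} yields $e_1>(3\Theta-2)A'$.

We claim that $f_1=y^5$. Let $r_i$ be its roots and $\tau=\min u(y-r_i)$. Since $\sum r_i=0$, all $u(r_i)\ge\tau$. If $f_1\ne y^5$, then Lemma \ref{fac}$(a)$, applied to a nonzero lower coefficient, gives $\tau\le bA'$. So $u(f_1)\le4\rho+bA'$, and \eqref{fj} gives $e_1+2A\ge2e_1+(4-b)A'$. Since $5\gamma<2$, this exceeds $5\gamma(e_1+A')$ by at least $(\Theta-b)A'\ge0$. That contradicts \eqref{con}, and the claim follows.

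Now \eqref{fj} gives $3u(y)\ge e_1+2A'$, so $\rho\ge u(y)>\Theta A'$. A nonzero $f_0$ would have $u(f_0)\le5\rho+A'<2e_1+2A$. So $f_0=0$.

Write $f_2=\sum g_jy^j$. The degrees of $g_0,g_1,g_2$ are $5b-1$, $4b-1$ and $2d$. Lemma \ref{rad}$(b)$ and \eqref{num1} give
$$u(g_0)>(5b-1)A',\qquad u(g_1)>(4b-1)\theta_{d-1}A',\qquad u(g_2)\ge2A'.$$
So $g_0=0$, and
$$f\equiv x_1y^5+x_1^2yg_1+x_1^2y^2g_2\pmod{x_1^3,\ x_1^2y^3}.$$
If $g_1=0$, the weights $\nu(x_1,y)=(2,1)$, with all other weights zero, violate \eqref{klt}. Otherwise Lemma \ref{fac} gives $x_2$ with $u(x_2)>\theta_{d-1}A'$ and $x_2^9\mid g_1$. Take $\nu$ from Lemma \ref{tail} for $g_2$, and extend it by $\nu(x_1,y)=(10,4)$. Then $A(\nu)=15$ and $\nu(f)\ge30$, which violates \eqref{klt}.

\step{Case $\alpha=2$.}
By \eqref{num2} and \eqref{con} we have $e_1>2A$, so \eqref{fj} holds. From $2A\le u(f_2)\le5\rho$ we get $A'\le\frac35A$. Then \eqref{con} gives $e_1>((5b+1)\phi-2)A$.

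A nonzero $f_0$ would have
$$u(f_0)\le(5b+2)\max(A',\rho/b)\le\tfrac35(5b+2)A<2e_1+2A .$$
So $f_0=0$, and then $f_1\neq0$ by \eqref{klt}. Since $u(f_1)>(5b+1)\phi A$, Lemma \ref{fac} gives $x_2$ with
\begin{equation}\label{e2}
e_2:=u(x_2)>\phi A,\qquad x_2^7\mid f_1,\qquad x_2^{12}\mid f_1\ \text{ if }b\ge4 .
\end{equation}
Write $f_2=y^5+\sum_{j\le3}g_jy^j$, and put $\ell=\min_j\ord_{x_2}(g_j)/(5-j)$.

\step{Claim.} $\ell>\frac12$.

Suppose not. Restrict $(x_3,\dots,x_d)$ to a general line through the origin, with coordinate $t$. Then degenerate $f_2$ to its initial form for the weights $(1,\ell,0)$ on $(x_2,y,t)$. This form is
$$\bar f=\prod_{i=1}^5\bigl(y-c_ix_2^\ell t^{b-\ell}\bigr),$$
where the $c_i$ have sum zero and are not all zero. At most four $c_i$ coincide. If $\ell>0$, at most three coincide, because the $c_i$ are permuted by a nontrivial root of unity.

Put $\eta=\frac14$ if $(\ell,b)=(0,2)$, and $\eta=\frac1b$ otherwise. For any valuation $\nu$, each factor of $\bar f$ has value at most $A(\nu)-\nu(x_2)-\nu(t)$. Except for one value of $c_i$, it also has value at most $\nu(x_2^\ell t^{b-\ell})$. Averaging these bounds gives
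$$\tfrac{1+\eta}5\nu(\bar f)\le A(\nu)-\nu(x_2)-\nu(t)+\eta\,\nu(x_2^\ell t^{b-\ell})\le A(\nu)-(1-\eta\ell)\nu(x_2).$$
So $\frac{1+\eta}5\operatorname{div}\bar f+(1-\eta\ell)\operatorname{div}x_2$ is log canonical. By semicontinuity, inversion of adjunction and homogeneity, the same holds with $f_2$ in place of $\bar f$. Since $u(f_2)\ge2A$, we obtain
$$\frac{e_2}A\le\frac{3-2\eta}{5(1-\eta\ell)}\le\frac35\cdot\frac{6b-4}{6b-3}\le\phi .$$
This contradicts \eqref{e2} and proves the Claim.

\medskip
By the Claim,
$$f_2\equiv y^5+x_2^3p+x_2^2y^2g\pmod{x_2^4,\ x_2^3y,\ x_2^2y^3},$$
where $p$ and $g$ are forms in $x_3,\dots,x_d$ of degrees $5b-3$ and $2d-2$. Let $A''$ be the log discrepancy of $u$ on $\bC[x_3,\dots,x_d]$. Put $c=u(y)$ and $\Sigma=e_2+c+A''\le A$.

From \eqref{e2} and $e_2+A''\le\frac35A$ we get $e_2>\Theta A''\ge11A''$ and $c+A''<\frac9{11}e_2$. Also $c\ge\frac35e_2$, since otherwise $u(f_2)=5c<2A$. Hence $e_2-c\ge2A''$ and $c\ge2A''$. So the monomials $x_2^4$, $x_2^3y$ and $x_2^2y^3$ have value at least $2\Sigma$.

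By Lemma \ref{rad}$(a)$, the operators $x_2\partial_{x_2}$ and $y\partial_y$ lower $u$ by at most $A-\Sigma$. The exponents $(0,5)$, $(3,0)$, $(2,2)$ are affinely independent. So each of $y^5$, $x_2^3p$ and $x_2^2y^2g$ has value at least $2\Sigma$. This gives $3c\ge2(e_2+A'')$, and then
$$u(p)\ge\tfrac13(e_2+10A'')>(5b-3)\theta_{d-2}A'',\qquad u(g)\ge2A''.$$

If $p=0$, the weights $\nu(x_1,x_2,y)=(10,3,2)$ violate \eqref{klt}, by \eqref{e2}. Otherwise Lemma \ref{fac} gives $x_3$ with $u(x_3)>\theta_{d-2}A''$. This forces $d>3$, so $b\ge4$ and $x_3^9\mid p$. Take $\nu$ from Lemma \ref{tail} for $g$, and extend it by $\nu(x_1,x_2,y)=(30,8,6)$. Then $A(\nu)=45$, $\nu(f_2)\ge30$ and $\nu(f)\ge90$. This again violates \eqref{klt}.
\end{proof}

\section{Fibrations by standard hypersurfaces}

We now extract a valuation from a fibration over a curve. The idea of testing the positivity of a family by valuations on one fibre is familiar from K-stability; see \cite{XZ}.

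\begin{prop}\label{slope}
Let $X$ be a smooth projective $n$-fold fibred over a curve $B$. Suppose that the canonical model of a general fibre $F$ is a standard hypersurface, and that $H^0(K_X)\to H^0(K_F)$ is surjective. Then $\vol(X)\ge\lambda_n(p_g(X)+d)-\frac{4n}b$.
\end{prop}
\begin{proof}
Replace $X$ by its relative canonical model, so that $F$ is a standard hypersurface. The divisor $K_{X/B}$ is nef by \cite{V}. Hence $M=K_X+2F$ is nef and $M+F$ is ample. Say that a section of $mK_F$ \emph{has weight} $\varepsilon\in\mathbb Z$ if it extends to a section of $mM-\varepsilon F$.

Let $V_j$ be the image of $H^0(K_X-jF)$ in $H^0(K_F)$, so that $\sum_{j\ge0}\dim V_j=p_g$. Since $F$ is general, a section vanishing to order $j+1$ along $F$ deforms with $F$. Differentiating shows that $V_{j+1}\subset V_j$. So we may choose the coordinates $x_i$ to have weights $\varepsilon_i\ge2$ with $\sum_{i=1}^d\varepsilon_i=p_g+d$.

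Let $s$ be as in Proposition \ref{val}. It has degree $m=5b$ and some weight $\varepsilon_0$. Put $m_0=m$ and $m_i=1$ for $i>0$. Let $D_i\in|m_iM-\varepsilon_iF|$ be the divisors of the extensions of $s,x_1,\dots,x_d$. They have no common point on $F$, since $s$ involves $y^5$. Intersect with $D_1,\dots,D_d,D_0$ in turn, discarding vertical components at each step. These intersections are proper and $M$ is nef, so
\begin{equation}\label{Mn}
M^n\ge\tfrac2b\bigl(p_g+d+\tfrac{\varepsilon_0}{5b}\bigr).
\end{equation}
In particular we may take $\varepsilon_0$ maximal.

\step{Claim.} $\varepsilon_0\ge5\gamma(p_g+d)$.

Fix a small rational $\eta>0$, and consider the polytope
$$\Lambda=\Bigl\{t\in\mathbb R_{\ge0}^{d+1}:\ \sum t_im_i\le m-1-\eta,\ \ \sum t_i\varepsilon_i\ge\varepsilon_0+\eta\Bigr\}.$$
Write $\hat A(v)=A(v)-\frac12v(f)$. We will find a valuation with
\begin{equation}\label{want}
v(x_i)\ge\varepsilon_i,\qquad\hat A(v)\le0,\qquad \hat A(v)+v(s)\le\varepsilon_0+O(\eta).
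\end{equation}
The Claim then follows from Proposition \ref{val} as $\eta\to0$. If $\Lambda$ is empty, take $v=a\deg$ with $a=\max\varepsilon_i/m_i$; it has $\hat A(v)=-a$.

Otherwise put $D_t=\sum t_iD_i$ for the vertices $t$ of $\Lambda$. Take a log resolution $\mu\colon X'\to X$ such that, for $G=\min_t\mu^*D_t$, the divisors $\mu^*D_t-G$ have no common point. For each $t$, the divisor $(m-1)M-\varepsilon_0F-D_t-\eta(M+F)$ is nef. Hence
$$P=\mu^*\bigl((m-1)M-\varepsilon_0F\bigr)-G$$
is nef and big. Let $F'$ be the strict transform of $F$. By Kawamata--Viehweg vanishing, the map
$$H^0(K_{X'}+F'+\lceil P\rceil)\to H^0(K_{F'}+\lceil P|_{F'}\rceil)$$
is surjective. Its source lies in $H^0(mM-(\varepsilon_0+1)F)$, so $s$ is not in its target. Thus there is a prime divisor $E$ on $F'$, of log discrepancy $A_F(E)>0$, such that
$$A_F(E)+o_0\le\min_{t\in\Lambda}\sum t_io_i,\qquad o_i:=\ord_E(D_i|_F).$$
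By linear programming duality, the minimum equals $q(\varepsilon_0+\eta)-a(m-1-\eta)$ for some rational $a,q\ge0$ with $o_i+am_i\ge q\varepsilon_i$ for all $i$. The minimum is positive, so $q>0$ and $a/q\le|\varepsilon_0|+1$.

Let $v=(\ord_E+a\deg)/q$ on the canonical ring of $F$, restricted to $\bC[x,y]$. Then $v(x_i)\ge\varepsilon_i$ and $v(s)\ge\varepsilon_0$. The number $\hat A(v)$ is the log order of $dx_1\wedge\dots\wedge dx_d\wedge dy/z$. This form has degree $-1$ and generates the canonical module of the cone over $F$. So $\hat A(v)=(A_F(E)-a)/q$, and
$$\hat A(v)+v(s)\le\varepsilon_0+\eta(1+a/q).$$
In particular $\hat A(v)\le O(\eta)$. Adding $\max(0,\hat A(v))\deg$ to $v$ gives \eqref{want}, which proves the Claim.

\medskip
Finally, $\vol(X)=\vol(M-2F)\ge M^n-2n\,M^d\cdot F$ by \cite[Theorem 2.2.15]{L}. The proposition follows from \eqref{Mn} and the Claim.
\end{proof}

\section{Proof of Theorem A}

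Put $e=p_g(X)-d\ge1$. The bound to be proved is
$$\Phi=\frac2b\Bigl(e-2+\frac\gamma b(e+2d)\Bigr).$$
If $\alpha=0$, then $\lambda_n=3(n+1)/n^2$. If $\alpha=1$, then $\lambda_n\le\frac3d$, since $\Theta\ge b$. If $\alpha=2$, then $\lambda_n\le\frac{16}{5d}$ by \eqref{num2}. At $e=1$, the value of $\Phi$ is respectively $3d/n^2$, at most $6/(17b^2)$, and negative. Hence in all cases
\begin{equation}\label{four}
\Phi\le\tfrac4{n^2}\bigl((n+1)e-2\bigr).
\end{equation}

If $d_1=n$, then $e\ge2$ and $\vol(X)\ge2e-2$ by \cite{K}. This is at least $\Phi$, by \eqref{four} for $n\ge4$ and directly for $n=3$.

So let $d_1=d$, and suppose that $\vol(X)<\Phi$. Apply Section 2 to the Stein factorization of the canonical map, with $H$ the moving part of $|K_X|$. Then $\delta\ge e$. By \eqref{four} we are in case $(a)$ of Proposition \ref{base}. With $\gamma_0=\frac{2-\alpha}3$, it gives
$$\vol(X)\ge P_3\bigl(\tfrac2b\bigr)=\frac2b\Bigl(\delta+\frac{\gamma_0\delta}b-\frac4{3b}\Bigr).$$
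For $\alpha=0$ this is at least $\Phi$, a contradiction. For $\alpha\ne0$ we obtain
$$(b+\gamma_0)(\delta-e)<(\gamma-\gamma_0)(e+2d)-\begin{cases}b-1&\text{if }\alpha=1,\\2b-\frac43&\text{if }\alpha=2.\end{cases}$$
By \eqref{num1} and \eqref{num2}, it follows that $\delta-e<e/20$ and
\begin{equation}\label{large}
\begin{aligned}
&\delta>17b^2-20b>3d^2&&\text{if }\alpha=1,\\
&\delta>\delta_0:=(2b-\tfrac43)/\gamma-3b\ge5b^2+\tfrac32b&&\text{if }\alpha=2.
\end{aligned}
\end{equation}
In particular $\delta\ge24$.

\step{Claim.} We may take $T=\bP(\cV)$ and $H=\pi^*\cO(1)$, where $\cV$ is a globally generated bundle of rank $d$ on a curve $B$.

Resolve $T$, and let $T=T_d\supset\dots\supset T_1$ be general successive sections by $|H|$. Let $g$ be the genus of $T_1$. Since $h^0(T_1,H)\ge e+1$ and $\delta<2e$, Clifford's theorem shows that $H|_{T_1}$ is nonspecial. So $g\le\delta-e$, and $\delta>4g+5$. By Hartshorne's theorem \cite[Theorem 4.1]{H}, a smooth curve of genus $g$ and self-intersection greater than $4g+5$ is birationally a section of a ruled surface. This applies to $T_1\subset T_2$. By vanishing, $q(T_i)=g$ for all $i$.

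If $g=0$, then $h^0(T,H)=\delta+d$. So $T$ maps birationally onto a variety of minimal degree $\delta>4$, which is a rational normal scroll \cite{EH}.

If $g>0$, the Albanese map of $T$ contracts the rulings of the general $T_2$, so its image is a curve. Let $G$ be a general fibre of its Stein factorization. Then $G\cap T_2$ is irreducible by Bertini's theorem, so it is a single ruling.

In both cases a model of $T$ is fibred over a curve $B$, with general fibre $G$ satisfying $H^{d-1}\cdot G=1$. Let $\cV$ be the subsheaf of the direct image of $\cO(H)$ generated by global sections. It has rank $d$, and $T\to\bP(\cV)$ is birational. This proves the Claim.

\medskip
Let $F$ be a general fibre of $X\to B$. If its canonical model were standard, then $p_g(F)=d$, and Proposition \ref{slope} would give $\vol(X)\ge\Phi$. So the conclusions of Proposition \ref{fibre} hold for the pull-back $L_F$ of the canonical class of that model.

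Let $\mu\in[\delta/d,\delta]$ be the maximal slope of a subbundle of $\cV$. The pseudoeffective cone of $\bP(\cV)$ is spanned by the classes $F$ and $H-\mu F$ (see \cite{Fu}). By Kawamata's extension theorem \cite[Theorem A]{Ka}, the map $H^0(m(K_X+F))\to H^0(mK_F)$ is surjective for $m\ge2$. For rational $0<t<\mu$, write
$$(t+1)K_X=t(K_X+F)+(K_X-tF).$$
The last term is $\bQ$-effective. Comparing moving parts as in \cite[Corollary 2.3]{CCJ} and letting $t\to\mu$, we find that
\begin{equation}\label{tr}
L|_F-\tfrac\mu{\mu+1}L_F\quad\text{is pseudoeffective.}
\end{equation}

\step{Case $\alpha=1$.}
By \eqref{tr} and Proposition \ref{fibre}$(a)$, we have $\xi\ge t:=\frac{3\delta}{d(\delta+d)}$. Using \eqref{large} and $d\ge4$, we get
$$\vol(X)\ge P_3(t)\ge\frac{3\delta}d-\frac{3d}\delta-\frac6{d^2}\ge\frac{3\delta}d-\frac5{2d}\ge\frac{3\delta}d-\frac2b .$$
The last number equals $\frac3d(\delta+2d)-\frac{4n}b\ge\Phi$, a contradiction.

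\step{Case $\alpha=2$.}
Put $\sigma=L^2\cdot H^{d-2}\cdot F$ and $x=\frac3{5b}\le\frac3{10}$, so that $\gamma/b\le x^2/2$. By \eqref{tr} and Propositions \ref{fibre}$(b)$ and \ref{base}$(a)$,
$$\tfrac b2\sigma\ge(1+x)\bigl(1-\tfrac2{\mu+1}\bigr),\qquad\tfrac b2\mu\xi\ge\mu-\tfrac2d .$$
Since $e\le\delta$, we also have
$$\tfrac b2\Phi\le\delta-\tfrac2d+\tfrac\gamma b(\delta-\delta_0)\le\delta-2+\tfrac12x^2\delta+\tfrac9{10}x .$$

Suppose that $\mu\ge(1-\frac x2)\delta$. We have $\vol(X)\ge\mu L^d\cdot F\ge\mu\sigma$, so $\frac b2\vol(X)\ge(1+x)(\mu-2)$. Hence
$$\tfrac b2(\vol(X)-\Phi)\ge x\bigl(\tfrac12(1-2x)\delta-\tfrac{29}{10}\bigr)>0,$$
a contradiction.

Suppose that $\mu\le(1-\frac x2)\delta$. The divisor class $\pi_*(L\cdot N)$ on $\bP(\cV)$ is pseudoeffective, of degree $\sigma-\xi$ on the fibres. Therefore
$$\vol(X)\ge L^2\cdot H^{d-1}\ge\delta\xi+(\sigma-\xi)(\delta-\mu)=\mu\xi+(\delta-\mu)\sigma .$$
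So $\frac b2\vol(X)\ge\delta-\frac2d+\Gamma(\mu)$, where
$$\Gamma(\mu)=(\delta-\mu)\Bigl(x-\frac{2(1+x)}{\mu+1}\Bigr).$$
This function is concave, and at the ends of the range of $\mu$ we have
\begin{align*}
\Gamma(\delta/d)&=\bigl(1-\tfrac1d\bigr)\tfrac{\delta}{\delta+d}\,x\,\bigl(\delta-5b^2-\tfrac32b\bigr)\ge\tfrac x3(\delta-\delta_0),\\
\Gamma\bigl((1-\tfrac x2)\delta\bigr)&\ge\tfrac12x^2\delta-\tfrac12 .
\end{align*}
Both values are at least $\frac\gamma b(\delta-\delta_0)$. So $\vol(X)\ge\Phi$. This last contradiction proves Theorem A. \qed

\section{Construction of Example B}

We choose weights $w_1,\dots,w_d,c$ for the variables $x_1,\dots,x_d,y$ that make the estimates of Section 4 sharp. Put $w=\sum w_i$. For a monomial $M$ of degree $5b+\alpha$, let $h(M)$ be its weight minus $2(w+c)$.

If $\alpha=0$, take $w_i=1$, $c=\frac23d$ and $M_0=y^5$.

If $\alpha\ne0$, take $w_d=1$. For $\alpha<k<d$, define $w_k$ and $M_k$ by
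$$w_k=\theta_{d-k+1}(w_k+\dots+w_d),\qquad M_k=(x_1\cdots x_{k-1}y)^2x_kx_{k+1}^{2(d-k)+3}.$$
Put $w'=w_{\alpha+1}+\dots+w_d$. For $\alpha=1$, complete the data by
$$c=\Theta w',\quad w_1=3c-2w',\qquad M_0=x_1y^5,\quad M_1=x_1^2yx_2^{4b-1}.$$
For $\alpha=2$, complete them by
\begin{gather*}
w_2=\Theta w',\qquad c=\tfrac23(w_2+w'),\qquad w_1=(5b+1)w_2-5c,\\
M_0=x_1^2y^5,\qquad M_1=x_1x_2^{5b+1},\qquad M_2=x_1^2x_2^3x_3^{5b-3}.
\end{gather*}
In all cases the definitions of $\theta_r$ and $\Theta$ give $h(M_k)=0$ and $c=\gamma w$. Also $h(x_1^{5b+\alpha})\ge0$, since $w_1\ge w_i$ and $bw_1\ge c$. For instance, $(w_1,\dots,w_d;c)$ is $(81,11,1;8)$ for $n=4$ and $(293,13,3,1;109)$ for $n=5$.

\begin{ex}[=Example B]
Multiply the weights by any positive integer that makes them integral, with $w_i\ge3$ and $c\ge2b$. Let $X$ be a smooth projective model of
$$z^2=f(t,x,y)=\sum_{h(M)\ge0}c_M(t)\,M\qquad\text{in }\mathbb A^1\times\bP(1^d,b,n+b),$$
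where $c_M$ is a general polynomial of degree $h(M)$.
\end{ex}

\begin{lem}\label{int}
Let $\mathcal P$ be the convex hull of the exponents of the monomials with $h\ge0$, in the hyperplane of degree $5b+\alpha$. For each $j$, the exponent of $Q_j=(x_1\cdots x_dy)^2x_j^2$ is an interior point of $\mathcal P$.
\end{lem}
\begin{proof}
Note that $h(Q_i)=2w_i>0$. Any affine function on the hyperplane has the form $M\mapsto\nu(M)-2\nu(x_1\cdots x_dy)$, for real weights $\nu$. Suppose that it is nonnegative on $\mathcal P$ and zero at $Q_j$. We must show that $\nu=0$.

The monomials $Q_i$ and $M_0$ show that all weights are nonnegative, and $\nu(x_j)=0$. If $\alpha=0$, then $x_j^{5b}$ gives $\nu=0$.

Let $\alpha\ne0$. If $\nu(x_{k+1})=0$, then $M_k$ gives $\nu(x_k)=0$; for $k=\alpha$ one also uses $M_0$. So $\nu(x_1)=0$, and then $x_1^{5b+\alpha}$ gives $\nu=0$.
\end{proof}

\begin{prop}
The variety $X$ has the following properties.
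\begin{enumerate}[$(a)$]
\item It is of general type, with $d_1=n-1$.
\item $p_g(X)=w-d$.
\item $\vol(X)=\lambda_nw-\frac{4n}b$.
\end{enumerate}
\end{prop}
\begin{proof}
By Khovanskii's theorem \cite{Kh}, the canonical forms of a general hypersurface in a torus, with full-dimensional Newton polytope, correspond to the interior lattice points of that polytope. The Newton polytope of $f$ is $\{(i,p):p\in\mathcal P,\ 0\le i\le h(p)\}$. By Lemma \ref{int}, the monomials $z\,t^i(x_1\cdots x_dy)x_j$ with $0<i<w_j$ give interior points for $z^2-f$. So the $w-d$ forms
$$t^{i-1}x_j\,dt\wedge\Omega\wedge dy/z$$
are regular on $X$. Their ratios generate the function field of $\bP^1\times\bP^{d-1}$. By Bertini's theorem $f$ is square-free, so the general fibre over this base has genus two. Hence $X$ is of general type, $d_1\ge d$ and $p_g(X)\ge w-d$.

Compactify the hypersurface in the weighted projective bundle over $\bP^1$ in which $x_i$, $y$ and $z$ have classes
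$$D-w_iF,\qquad bD-cF,\qquad(n+b)D-(w+c)F,$$
where $D$ is the tautological class and $F$ is a fibre. The closure $\overline X$ is normal, and $K_{\overline X}=D-2F$ by adjunction. The sections $x_1,\dots,x_d,y$ have no common zero on $\overline X$. So $K_{\overline X}$ is nef and $D^n=\frac2b(w+\frac cb)=\lambda_nw$. Therefore
$$\vol(X)\le K_{\overline X}^n=\lambda_nw-\tfrac{4n}b\le\lambda_n(p_g(X)+d)-\tfrac{4n}b .$$
By Theorem A, both inequalities are equalities. This proves $(b)$ and $(c)$. The forms above then span $H^0(K_X)$, so $d_1=n-1$.
\end{proof}

\section{Related problems}

When $3\nmid n$, the genera in Example B form an arithmetic progression whose difference grows rapidly with $n$. We have not determined the least volume for each individual genus.

\begin{ques}
For which values of $p_g$ does equality hold in Theorem A? If $3\nmid n$ and $p_g$ is large, is every extremal variety birational to a hypersurface in one of the bundles of Section 7?
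\end{ques}

The method of Section 5 does not depend on the genus two fibration, but Sections 3 and 4 do.

\begin{ques}
What is the optimal Noether inequality for $n$-folds with $d_1=n-2$?
\end{ques}

\end{document}
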